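\documentclass[12pt]{amsart}
\usepackage{amssymb}
\title{Boundary Amenability without Cocompactness}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newcommand{\G}{\Gamma}
\newcommand{\dk}{\Delta K}
\newcommand{\bk}{\partial K}
\newcommand{\bx}{\partial X}
\newcommand{\e}{\varepsilon}
\newcommand{\prob}{\operatorname{Prob}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\UU}{\mathcal{U}}
\newcommand{\ip}[1]{\langle#1\rangle}

\begin{document}
\begin{abstract}
Let a group $\G$ act on a countable fine hyperbolic graph $K$ and on a
compact space $Y$, and let $\dk$ be Bowditch's compactification of $K$.
We prove that $\G$ acts amenably on $\dk\times Y$ if and only if the
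stabilizer of each point of $\dk$ acts amenably on $Y$. This extends a
theorem of Ozawa from actions with finite quotient to all actions.
The same criterion holds for convergence actions, so a convergence group
is exact if and only if its parabolic subgroups are. We also show that
every acylindrical action of a countable group on a separable hyperbolic
space is amenable on the boundary with respect to every measure.
The proofs rest on an entropy estimate for reversible random walks.
\end{abstract}
\maketitle

\section{Introduction}
Exactness of a discrete group amounts to the existence of an amenable
action on a compact space, and in negative curvature the natural candidate
for this space is a boundary. Adams \cite{adams} showed that the candidate
works for hyperbolic groups. Kaimanovich \cite{kaimanovich} treated closed
isometry groups of proper hyperbolic spaces, assuming either that the space
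is exponentially bounded, or that it is $\mathrm{CAT}(-1)$ and the critical
exponent is finite. He also showed that amenability can fail without these
assumptions. Ozawa \cite{ozawa} considered a group $\G$ acting with finite
quotient on a fine hyperbolic graph $K$, with Bowditch's compactification
$\dk$ \cite{bowditch}. He proved that $\G$ acts amenably on $\dk\times Y$
whenever the vertex stabilizers act amenably on the compact $\G$-space $Y$.
For relatively hyperbolic groups, his theorem has been refined in several
directions \cite{bartels}\cite{karpinski}\cite{oyakawa1}\cite{cty}, and
\cite{ozawa2} contains a counterpart for $\Lambda$-trees.

The method of \cite{kaimanovich}\cite{ozawa} is to average over the points
near a geodesic ray, and it needs uniform control of the number of these
points. In \cite{ozawa} this control comes from the finite quotient, which
makes $K$ uniformly fine. We will show that, with no such control,
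the stabilizers of points are the only obstruction to amenability.

\begin{thm}\label{thm:fine}
Let $K$ be a countable fine hyperbolic graph and $Y$ be a compact space,
and let a group $\G$ act on both. The diagonal action of $\G$ on
$\dk\times Y$ is amenable if and only if the stabilizer $\G^z$ acts
amenably on $Y$ for every $z\in\dk$.
\end{thm}

Throughout, compact spaces are Hausdorff, graphs are connected, and groups
act on topological spaces by homeomorphisms. If $K$ is uniformly fine, the
condition at the boundary points follows from the condition at the vertices
(see the end of Section~\ref{sec:amen}), and Theorem~\ref{thm:fine} becomes
Ozawa's theorem. In general it cannot be left out: every finitely generated
group acts properly on a locally finite hyperbolic graph with a single
boundary point, namely its combinatorial horoball \cite{gm}.
An exact subgroup of $\G$ acts amenably on the Stone-\v Cech
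compactification $\beta\G$, so the choice $Y=\beta\G$ gives a criterion
for exactness.

\begin{cor}
A group acting on a countable fine hyperbolic graph $K$ is exact if and
only if the stabilizers of all points of $\dk$ are exact.
\end{cor}

Our proof uses very little of the graph, and it applies equally to
arbitrary convergence actions.

\begin{thm}\label{thm:conv}
Let $\G$ act as a convergence group on a compact metrizable space $M$, and
let $Y$ be a compact $\G$-space. The action of $\G$ on $M\times Y$ is
amenable if and only if every parabolic subgroup acts amenably on $Y$.
In particular, the action on $M$ is amenable if and only if all parabolic
subgroups are amenable, and $\G$ is exact if and only if they are all exact.
\end{thm}

This covers proper actions on proper hyperbolic spaces \cite{tukia}. Thus,
for discrete groups, the growth conditions in Kaimanovich's theorems can be
replaced by a necessary and sufficient condition. It also covers the action
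of a finitely generated group on a non-trivial Floyd boundary
\cite{karlsson}. We deduce in Section~\ref{sec:app} that a convergence group
with amenable parabolic subgroups is bi-exact, so that its von Neumann
algebra is solid.

For spaces that are neither fine nor proper, we have the following.

\begin{thm}\label{thm:acyl}
Let a countable group $\G$ act isometrically on a separable geodesic
hyperbolic space $X$, and let $\mu$ be a quasi-invariant Borel probability
measure on $\bx$.
\begin{enumerate}
\item If the diagonal action on $((\bx)^k,\mu^k)$ is amenable for some
$k\geq1$, then the action on $(\bx,\mu)$ is amenable.
\item If the action on $X$ is acylindrical, then the action on $(\bx,\mu)$
is amenable, and its orbit equivalence relation is hyperfinite on a conull
set.
\end{enumerate}
\end{thm}

Borel hyperfiniteness of the boundary action is known for mapping class
groups acting on curve graphs \cite{ps}, for acylindrical actions on trees
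\cite{koss}, and, by Oyakawa \cite{oyakawa2}, for one specially constructed
Cayley graph of each countable acylindrically hyperbolic group. Karpinski,
Osajda and Oyakawa \cite[Question~1]{koo} ask whether it holds for all
acylindrical actions on hyperbolic Cayley graphs. Theorem~\ref{thm:acyl}
answers this affirmatively modulo a null set, for every measure. We do not
know how to remove the null set.

The three theorems have a common proof. In each situation, the action on
triples of distinct boundary points is easy to understand. The main step is
Theorem~\ref{thm:power}, which says that amenability descends from a power
$Z^k$ to $Z$ for a class of actions containing all those above. Such a
descent is false in general: the action of $\mathrm{SL}_3(\mathbb{Z})$ on
the real projective plane is not amenable for the Lebesgue measure, while
its fourth power is. We prove Theorem~\ref{thm:power} by showing that the
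steps of a reversible random walk on $Z$ reveal only a sublinear amount of
information about its starting point.

\section{Hyperbolic Spaces and Fine Graphs}
This section contains the geometry that we need. Let $(X,d)$ be a separable
geodesic $\delta$-hyperbolic space, not necessarily proper, with a base point
$o$. We refer to \cite{vaisala} for the following facts. The Gromov product
\[
\ip{x,y}_w=\tfrac12\big(d(x,w)+d(y,w)-d(x,y)\big)
\]
extends to $x,y\in X\cup\bx$ as the infimum of $\liminf\ip{x_n,y_n}_w$ over
all sequences $x_n\to x$ and $y_n\to y$ in $X$. We write $\approx$ for
equality up to an additive constant depending only on $\delta$. For any such
sequences, the upper and lower limits of $\ip{x_n,y_n}_w$ are
$\approx\ip{x,y}_w$. The inequality
\begin{equation}\label{eq:hyp}
\ip{x,z}_w\geq\min\{\ip{x,y}_w,\ip{y,z}_w\}-C
\end{equation}
holds for $x,y,z\in X\cup\bx$, with $C=C(\delta)$. For $x,y\in X$, the
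distance from $w$ to a geodesic $[x,y]$ is $\approx\ip{x,y}_w$. We equip
$\bx$ with a visual metric $\rho$, so that $\rho(z,z')$ is comparable to
$\exp(-c\ip{z,z'}_o)$ for some $c>0$. This metric is complete and separable.

A graph $K$ is \emph{fine} if each edge lies on only finitely many circuits
of any given length. If $K$ is countable, fine and hyperbolic, Bowditch
\cite[Section~8]{bowditch} defined a compact topology on
$\dk=V(K)\cup\bk$. We will use only that automorphisms of $K$ act on $\dk$
by homeomorphisms, and that $\bk$ inherits its usual topology.

The following property takes the place of a growth condition.

\begin{defn}\label{defn:cycle}
An action of $\G$ on a metric space $(Z,\rho)$ has \emph{no expanding
cycles} if for every $\e>0$ there are $r>0$ and subsets $Z_g\subset Z$,
$g\in\G$, with the following properties.
\begin{enumerate}
\item[(a)] If $z,z'\in Z_g$ and $\rho(z,z')\le r$, then $\rho(gz,gz')\le\e$.
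\item[(b)] For every $z\in Z$ and every non-empty finite $T\subset\G$, there
is $t\in T$ such that $tz\in Z_{st^{-1}}$ for all $s\in T$.
\end{enumerate}
\end{defn}

One should think of $Z\setminus Z_g$ as the region where $g$ may expand.
Condition (b) says that one cannot follow a closed path in $\G$ and expand at
every step. The sets $Z_g$ are not required to be Borel.

\begin{lem}\label{lem:cycle}
If $\G$ acts isometrically on $X$, then its action on $\bx$ has no expanding
cycles.
\end{lem}
\begin{proof}
Let $Z_g$ be the set of $z\in\bx$ for which there is a sequence $x_n\to z$ in
$X$ with $d(o,gx_n)\geq d(o,x_n)$ for all $n$. If $(x_n)$ and $(x_n')$ are
such sequences for $z$ and $z'$, then
$\ip{gx_n,gx_n'}_o\geq\ip{x_n,x_n'}_o$. Hence $g$ is Lipschitz on $Z_g$ with
a constant independent of $g$, which gives (a).

Given $z$ and $T$, take any sequence $x_n\to z$. After passing to a
subsequence, one element $t\in T$ minimizes $s\mapsto d(o,sx_n)$ on $T$ for
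all $n$. The sequence $(tx_n)$ shows that $tz\in Z_{st^{-1}}$ for all
$s\in T$.
\end{proof}

We turn to the space $\Theta(Z)\subset Z^3$ of triples of distinct points.

\begin{lem}\label{lem:triple}
There is $D=D(\delta)$ with the following property. For every
$\theta\in\Theta(\bx)$ and $R>0$, there are an open neighborhood $U$ of
$\theta$ and $a,b\in X$ with $d(a,b)\geq R$ such that every isometry $g$ of
$X$ with $gU\cap U\neq\emptyset$ satisfies $d(a,ga)\le D$ and $d(b,gb)\le D$.
\end{lem}
\begin{proof}
For $\theta=(z_1,z_2,z_3)$ and $x\in X$, put
\[
\ell_\theta(x)=\ip{z_1,z_2}_x,\qquad
\tau_\theta(x)=\ip{z_1,z_3}_x-\ip{z_2,z_3}_x .
\]
There is $C'=C'(\delta)$ such that
\begin{equation}\label{eq:coord}
d(x,x')\le|\tau_\theta(x)-\tau_\theta(x')|
+2\ell_\theta(x)+2\ell_\theta(x')+C'.
\end{equation}
Indeed, if the $z_i$ are in $X$, then $\tau_\theta(x)$ equals
$\frac12(d(x,z_1)-d(x,z_2))$ plus a constant. So $\tau_\theta$ is
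$1$-Lipschitz on $X$ and isometric on $[z_1,z_2]$, and \eqref{eq:coord}
follows by projecting $x$ and $x'$ to $[z_1,z_2]$. For boundary points, we
pass to the limit.

Now fix $\theta\in\Theta(\bx)$. For large $t$, take $y\in X$ with
$\ip{y,z_1}_o>t$ and let $x\in[o,y]$ be at distance $t$ from $o$.
By \eqref{eq:hyp}, we have $\ip{x,z_1}_o\approx t$ and
$\ip{x,z_2}_o\approx\ip{z_1,z_2}_o$. Therefore
\[
\ell_\theta(x)\approx d(o,x)+\ip{z_1,z_2}_o-\ip{x,z_1}_o-\ip{x,z_2}_o
\approx0 .
\]
Using two values of $t$, we find $a$ and $b$ with $d(a,b)\geq R$ and
$\ell_\theta(a)\approx\ell_\theta(b)\approx0$. By \eqref{eq:hyp} again,
$\theta$ has an open neighborhood $U$ such that
$\ell_{\theta'}(x)\approx0$ and $\tau_{\theta'}(x)\approx\tau_\theta(x)$ for
$\theta'\in U$ and $x\in\{a,b\}$. Suppose that $\theta'$ and $g\theta'$ are
both in $U$. For $x\in\{a,b\}$, we have $\ell_{g\theta'}(x)\approx0$ and
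\[
\ell_{g\theta'}(gx)=\ell_{\theta'}(x)\approx0,\qquad
\tau_{g\theta'}(gx)=\tau_{\theta'}(x)\approx\tau_{g\theta'}(x).
\]
Inequality \eqref{eq:coord} for $g\theta'$ gives $d(x,gx)\approx0$.
\end{proof}

Let $I$ be a countable $\G$-set. We say that an action of $\G$ on a
topological space is \emph{wandering relative to $I$} if for every point there
are an open neighborhood $U$ and an element $i\in I$ such that
$\{gi : g\in\G,\ gU\cap U\neq\emptyset\}$ is finite. The next lemma is a
qualitative form of the circuit argument in \cite[Lemma~7]{ozawa}.

\begin{lem}\label{lem:fine}
If $\G$ acts on a countable fine hyperbolic graph $K$, then its action on
$\Theta(\bk)$ is wandering relative to $V(K)$.
\end{lem}
\begin{proof}
Let $U$, $a$ and $b$ be given by Lemma~\ref{lem:triple}. Increasing $D$ and
taking $R$ large, we may assume that $a$ and $b$ are vertices, and that a
geodesic $\alpha$ between them contains a vertex $v$ at distance more than
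$3D$ from both. Suppose $gU\cap U\neq\emptyset$. Choose geodesics $\beta_a$
from $a$ to $ga$ and $\beta_b$ from $b$ to $gb$. They have length at most $D$
and are disjoint. Neither contains $gv$, which is at distance more than $2D$
from $a$ and from $b$.

Assume $gv\notin\alpha$. Follow $g\alpha$ from $gv$ in both directions until
it first meets the connected subgraph $L=\beta_a\cup\alpha\cup\beta_b$, say at
$x$ and $y$. Joining $x$ to $y$ by a simple path in $L$, we get a circuit
through $gv$ of length at most $2d(a,b)+2D$. This simple path contains an edge
of $\alpha$. Otherwise it would lie in one of $\beta_a$ and $\beta_b$, say the
former, and we would have $d(gv,a)\le d(y,x)+d(x,a)\le2D$.
Since $K$ is fine, only finitely many circuits of this length contain an edge
of $\alpha$. So there are finitely many possibilities for $gv$.
\end{proof}

Let $\prob(I)\subset\ell_1(I)$ be the set of probability measures on $I$, with
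the $\ell_1$-norm and the action $(s\zeta)(i)=\zeta(s^{-1}i)$.

\begin{lem}\label{lem:wander}
If an action of a countable group $\G$ on a separable metric space $\Theta$ is
wandering relative to $I$, then there is an equivariant Borel map
$\Theta\to\prob(I)$.
\end{lem}
\begin{proof}
Choose pairs $(U_n,i_n)$, $n\geq1$, as in the definition, such that the $U_n$
cover $\Theta$. For $\theta\in\Theta$, take the least $n$ with
$\theta\in\G U_n$ and put $F(\theta)=\{gi_n : \theta\in gU_n\}$. This set is
non-empty. It is finite, because $\theta\in gU_n\cap hU_n$ implies
$h^{-1}gU_n\cap U_n\neq\emptyset$. We have $F(s\theta)=sF(\theta)$, and
$\{\theta : i\in F(\theta)\}$ is Borel for each $i$. Send $\theta$ to the
uniform measure on $F(\theta)$.
\end{proof}

\section{Amenable Actions}\label{sec:amen}
We use both the topological and the measurable notions of amenability; see
\cite{ar}\cite{bo}.

\begin{defn}
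An action of $\G$ on a compact space $\Omega$ is \emph{amenable} if, given a
finite $E\subset\G$ and $\e>0$, one can find a continuous
$\eta\colon\Omega\to\prob(\G)$ with $\|s\eta_x-\eta_{sx}\|<\e$ for all
$s\in E$ and $x\in\Omega$.

Let a countable group $\G$ act on a space $Z$ with a Borel probability measure
$\mu$, and let $I$ be a countable $\G$-set. We say that $(Z,\mu)$ is
\emph{amenable relative to $I$} if there are Borel maps
$\zeta^m\colon Z\to\prob(I)$ such that
\[
\lim_{m\to\infty}\int_Z\|s\zeta^m_z-\zeta^m_{sz}\|\,d\mu(z)=0
\quad\mbox{for all }s\in\G.
\]
When $I=\G$, we simply say that $(Z,\mu)$, or the action on it, is
\emph{amenable}.
\end{defn}

For a quasi-invariant measure on a standard Borel space, the last notion is
Zimmer's amenability. Relative amenability passes from $\mu$ to any measure
that is absolutely continuous with respect to $\mu$. Topological amenability
passes to closed invariant subsets. It also passes to any subgroup $\Lambda$,
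since there is a $\Lambda$-equivariant map $\G\to\Lambda$.

\begin{thm}\label{thm:power}
Let a countable group $\G$ act on a separable metric space $(Z,\rho)$ with no
expanding cycles. Let $\mu$ be a quasi-invariant Borel probability measure on
$Z$ and $I$ be a countable $\G$-set. If $(Z^k,\mu^k)$ is amenable relative to
$I$ for some $k\geq1$, then so is $(Z,\mu)$.
\end{thm}

We keep these hypotheses until the theorem is proved. Fix a finite symmetric
set $S\subset\G$ containing $1$. It suffices to find maps that are
asymptotically equivariant for $s\in S$. Let $\omega_g>0$ be the
Radon-Nikodym derivative determined by
$\int F(gz)\omega_g(z)\,d\mu(z)=\int F\,d\mu$. It satisfies
$\omega_{gh}(z)=\omega_g(hz)\omega_h(z)$ almost everywhere. We put
\[
\Xi(g)=\int_Z\omega_g^{1/2}\,d\mu\in(0,1].
\]
Define transition probabilities by the Metropolis rule
\[
p(z,s)=\frac{\min\{1,\omega_s(z)\}}{|S|}\quad(s\in S\setminus\{1\}),\qquad
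p(z,1)=1-\sum_{s\neq1}p(z,s).
\]
They are strictly positive, and $p(z,s)=\omega_s(z)p(sz,s^{-1})$ almost
everywhere.

Consider the following random walk. The point $z_0$ has law $\mu$. Given the
past, $s_l\in S$ has law $p(z_{l-1},\cdot\,)$, and $z_l=s_lz_{l-1}$. We write
\[
g_l=s_l\cdots s_1,\qquad \gamma=(s_1,\ldots,s_n),\qquad
\bar\gamma=(s_n^{-1},\ldots,s_1^{-1}),
\]
with $g_0=1$. The probability of $\gamma$ given $z_0=z$ is
$p_\gamma(z)=\prod_{l=1}^np(g_{l-1}z,s_l)$. The cocycle identity gives
\begin{equation}\label{eq:rev}
p_\gamma(z)=\omega_{g_n}(z)\,p_{\bar\gamma}(g_nz).
\end{equation}
Hence the walk is \emph{reversible}: $(z_n,\bar\gamma)$ has the same law as
$(z_0,\gamma)$. In particular, every $z_l$ has law $\mu$. Let
$\pi(\gamma)=\int p_\gamma\,d\mu$ and put
\[
H_n=-\E\log\pi(\gamma),\qquad h=-\E\log p(z_0,s_1)\le\log|S|.
\]
The difference $H_n-nh$ is the mutual information of $z_0$ and $\gamma$.
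The first lemma is in the spirit of Avez's inequality between entropy and
spectral radius \cite{avez}.

\begin{lem}\label{lem:xi}
We have $-\E\log\Xi(g_n)\le H_n-nh$.
\end{lem}
\begin{proof}
Given $\gamma$, the law of $z_0$ is $\pi(\gamma)^{-1}p_\gamma\,d\mu$.
So \eqref{eq:rev} yields
\[
\Xi(g_n)=\E\left[\frac{\pi(\gamma)}
{\big(p_\gamma(z_0)\,p_{\bar\gamma}(z_n)\big)^{1/2}}\ \middle|\ \gamma\right].
\]
Both $\log p_\gamma(z_0)$ and $\log p_{\bar\gamma}(z_n)$ have expectation
$-nh$. Jensen's inequality now gives $\E\log\Xi(g_n)\geq-H_n+nh$.
\end{proof}

The next lemma is an instance of the forward-backward martingale decomposition
of Lyons and Zheng \cite{lz}.

\begin{lem}\label{lem:drift}
If $\varphi\colon Z\times S\to\R$ is a bounded Borel function with
$\varphi(sz,s^{-1})=-\varphi(z,s)$, then
\[
\E\max_{0\le j\le n}\Big|\sum_{l=1}^j\varphi(z_{l-1},s_l)\Big|=O(\sqrt n).
\]
\end{lem}
\begin{proof}
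Let $b(z)=\sum_sp(z,s)\varphi(z,s)$ and put
\[
d_l=\varphi(z_{l-1},s_l)-b(z_{l-1}),\qquad
d_l'=\varphi(z_l,s_l^{-1})-b(z_l).
\]
Then $d_1,\ldots,d_n$ are bounded martingale differences. By reversibility, so
are $d_n',\ldots,d_1'$. Moreover,
\[
2\sum_{l=1}^j\varphi(z_{l-1},s_l)
=\sum_{l=1}^jd_l-\sum_{l=1}^nd_l'+\sum_{l=j+1}^nd_l'+b(z_0)-b(z_j).
\]
The assertion follows from Doob's $L^2$ maximal inequality.
\end{proof}

The following estimate is the only place where the absence of expanding cycles
is used. The idea is to describe $\gamma$ in both directions from a well-chosen
time $j$. The approximate position of $z_j$ then suffices to predict the law of
almost every step from the steps already described.

\begin{lem}\label{lem:entropy}
We have $\limsup_nH_n/n\le h$.
\end{lem}
\begin{proof}
Let $\e>0$. There is $q\colon Z\times S\to(0,1]$ such that $\sum_sq(z,s)=1$,
each $\log q(\,\cdot\,,s)$ is bounded and Lipschitz, and
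\[
-\E\log q(z_0,s_1)\le h+\e.
\]
To obtain it, replace $p$ by $(1-\kappa)p+\kappa/|S|$ for a small $\kappa>0$,
approximate this in $L^1(\mu)$ by Lipschitz functions with values in
$[\kappa/|S|,1]$, and normalize. Take $L\geq1$ with $-\log q\le L$. Take
$\e'>0$ such that $\rho(z,z')\le\e'$ implies
$|\log q(z,s)-\log q(z',s)|\le\e$ for all $s$.

Let $r$ and $(Z_g)_g$ be as in Definition~\ref{defn:cycle} for $\e'$. Since $Z$
is separable, there are Borel sets $B_1,\ldots,B_N$ of diameter at most $r$
whose union $B$ has measure at least $1-\e/L$. Each set $g(B_a\cap Z_g)$ has
diameter at most $\e'$. Choose a point $y(a,g)$ in it, or an arbitrary point of
$Z$ if it is empty.

Let $0\le j\le n$ and $1\le a\le N$. For $\gamma\in S^n$, put
$y_l=y(a,g_lg_j^{-1})$ and
\[
Q_{j,a}(\gamma)=\prod_{l=1}^jq(y_l,s_l^{-1})\prod_{l=j+1}^nq(y_{l-1},s_l).
\]
For $l\le j$, the point $y_l$ depends only on $s_{l+1},\ldots,s_j$. For $l>j$,
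the point $y_{l-1}$ depends only on $s_{j+1},\ldots,s_{l-1}$. Summing
successively over $s_1,\ldots,s_j$ and then over $s_n,\ldots,s_{j+1}$, we see
that $Q_{j,a}$ is a probability measure on $S^n$. Let $Q$ be the average of
these $N(n+1)$ measures. By Gibbs' inequality,
\begin{equation}\label{eq:gibbs}
H_n\le-\E\log Q(\gamma).
\end{equation}

Fix a sample $(z_0,\gamma)$ and let $J=\{0\le l\le n : z_l\in B\}$. If $J$ is
non-empty, apply condition (b) to $z_0$ and $T=\{g_l : l\in J\}$. We obtain
$j\in J$ such that $z_j\in Z_{g_lg_j^{-1}}$ for all $l\in J$. Choose $a$ with
$z_j\in B_a$. Since $z_l=g_lg_j^{-1}z_j$, we have
\[
\rho(y_l,z_l)\le\e'\quad\mbox{for all }l\in J.
\]
If $J$ is empty, choose $j$ and $a$ arbitrarily. In either case, at most
$n+1-|J|$ factors of $Q_{j,a}(\gamma)$ involve a point $y_l$ with $l\notin J$.
Therefore
\begin{align*}
-\log Q_{j,a}(\gamma)\le{}&-\sum_{l=1}^j\log q(z_l,s_l^{-1})
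-\sum_{l=j+1}^n\log q(z_{l-1},s_l)\\
&+n\e+L(n+1-|J|).
\end{align*}
With $\varphi(z,s)=\log q(z,s)-\log q(sz,s^{-1})$, this gives
\begin{align*}
-\log Q(\gamma)\le{}&\log(N(n+1))-\sum_{l=1}^n\log q(z_{l-1},s_l)\\
&+\max_{0\le j\le n}\Big|\sum_{l=1}^j\varphi(z_{l-1},s_l)\Big|
+n\e+L(n+1-|J|).
\end{align*}
The choices of $j$ and $a$ no longer appear, and both sides are measurable.
We have $L\,\E(n+1-|J|)\le(n+1)\e$. Taking expectations and using
\eqref{eq:gibbs} and Lemma~\ref{lem:drift}, we get
$\limsup_nH_n/n\le h+3\e$.
\end{proof}

Define an operator $P$ on the real Hilbert space $L^2(Z,\mu;\ell_2(I))$ by
\[
(Pf)(z)=\sum_{s\in S}p(z,s)\,s^{-1}f(sz).
\]
Then $\ip{Pf,f'}=\E\ip{f(z_1),s_1f'(z_0)}$. By reversibility, $P$ is a
self-adjoint contraction. For a real function $V\in L^\infty(Z,\mu)$, we put
$P_V=e^{-V/2}Pe^{-V/2}$.

\begin{lem}\label{lem:norm}
For every $V$, we have $\|P_V\|\geq\exp(-\int V\,d\mu)$.
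\end{lem}
\begin{proof}
Let $(W,\nu)=(Z^{k-1},\mu^{k-1})$ and let $\tilde\omega_g$ be its Radon-Nikodym
derivative, so that $\int\tilde\omega_g^{1/2}\,d\nu=\Xi(g)^{k-1}$. Let
$\zeta^m\colon Z\times W\to\prob(I)$ witness the relative amenability of $Z^k$.
Define unit vectors $f_m(z)\in\ell_2(I)$ by
\[
f_m(z)(i)=\Big(\int_W\zeta^m_{z,w}(i)\,d\nu(w)\Big)^{1/2}.
\]
We have $f_m(gz)(i)^2=\int\zeta^m_{gz,gw}(i)\,\tilde\omega_g(w)\,d\nu(w)$.
Hence, by the Cauchy-Schwarz inequality,
\begin{align*}
\ip{f_m(gz),gf_m(z)}
&\geq\int_W\tilde\omega_g(w)^{1/2}\sum_{i\in I}
\big(\zeta^m_{gz,gw}(i)\,(g\zeta^m_{z,w})(i)\big)^{1/2}\,d\nu(w)\\
&\geq\int_W\tilde\omega_g(w)^{1/2}
\big(1-\tfrac12\|g\zeta^m_{z,w}-\zeta^m_{gz,gw}\|\big)\,d\nu(w).
\end{align*}
For each $g$, the last expression tends to the constant $\Xi(g)^{k-1}$ in
$L^1(\mu)$ as $m\to\infty$.

Put $V_n=\frac12\sum_{l=1}^n(V(z_{l-1})+V(z_l))$. Then
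\[
\|P_V\|^n\geq\ip{P_V^nf_m,f_m}
=\E\big[e^{-V_n}\ip{f_m(g_nz_0),g_nf_m(z_0)}\big].
\]
For fixed $n$, the element $g_n$ takes finitely many values and $V_n$ is
bounded, so we may let $m\to\infty$. By Jensen's inequality and
Lemma~\ref{lem:xi},
\[
\|P_V\|^n\geq\E\big[e^{-V_n}\Xi(g_n)^{k-1}\big]
\geq\exp\Big(-n\int V\,d\mu-(k-1)(H_n-nh)\Big).
\]
Take $n$-th roots and apply Lemma~\ref{lem:entropy}.
\end{proof}

What remains is a variant of Kesten's criterion \cite{kesten}; see
\cite{delaroche}\cite{cdfk} for related criteria for actions and groupoids.
The potentials $V$ serve to spread the almost invariant vectors evenly over
$Z$.

\begin{proof}[Proof of Theorem~\ref{thm:power}]
Let $\mathcal{C}$ be the convex set of non-negative Borel maps
$u\colon Z\to\ell_1(I)$ with $\int|u|\,d\mu=1$, where $|u|(z)=\|u_z\|$.
For $u\in\mathcal{C}$, put
\[
\DD(u)=1-\ip{Pu^{1/2},u^{1/2}}
=\tfrac12\,\E\|s_1u_{z_0}^{1/2}-u_{z_1}^{1/2}\|_2^2 .
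\]
The function $\DD$ is convex, because $(x,y)\mapsto\sqrt{xy}$ is concave.
Since $P_V$ is self-adjoint and preserves positivity, its norm is the supremum
of its Rayleigh quotients at the vectors $e^{V/2}u^{1/2}$. Using $1-t\le e^{-t}$
and Jensen's inequality, we get
\[
\|P_V\|=\sup_{u\in\mathcal{C}}\frac{1-\DD(u)}{\int e^V|u|\,d\mu}
\le\sup_{u\in\mathcal{C}}\exp\Big(-\DD(u)-\int V|u|\,d\mu\Big).
\]
By Lemma~\ref{lem:norm}, it follows that
\begin{equation}\label{eq:dual}
\inf_{u\in\mathcal{C}}\Big(\DD(u)+\int V(|u|-1)\,d\mu\Big)\le0
\quad\mbox{for all }V\in L^\infty(Z,\mu).
\end{equation}
We claim that $0$ is in the closure of the convex set
\[
\{(t,|u|-1) : u\in\mathcal{C},\ t\geq\DD(u)\}\subset\R\oplus L^1(Z,\mu).
\]
Otherwise, the Hahn-Banach theorem gives $c\in\R$ and $V\in L^\infty(Z,\mu)$
such that $ct+\int V(|u|-1)\,d\mu\geq1$ on this set. Since $t\geq0$ there, we
may increase $c$ and assume $c>0$. This contradicts \eqref{eq:dual} for $V/c$.

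So there are $u^m\in\mathcal{C}$ with $\DD(u^m)\to0$ and $|u^m|\to1$ in $L^1$.
Let $\zeta^m_z=u^m_z/\|u^m_z\|$, or a fixed point mass if $u^m_z=0$. Then
\[
\big\|(\zeta^m)^{1/2}-(u^m)^{1/2}\big\|_{L^2}^2
=\int\big(1-|u^m|^{1/2}\big)^2\,d\mu\to0,
\]
and hence $\DD(\zeta^m)\to0$. Since
$\|\xi-\xi'\|\le2\|\xi^{1/2}-(\xi')^{1/2}\|_2$ for $\xi,\xi'\in\prob(I)$, we
obtain
\[
\sum_{s\in S}\int p(z,s)\,\|s\zeta^m_z-\zeta^m_{sz}\|^2\,d\mu(z)\to0.
\]
As $p>0$, the uniformly bounded functions $\|s\zeta^m_z-\zeta^m_{sz}\|$ tend to
$0$ in measure, and so in $L^1(\mu)$, for every $s\in S$.
\end{proof}

\begin{cor}\label{cor:atoms}
Let a countable group $\G$ act on a separable metric space $Z$ with no
expanding cycles. Suppose that the action on $\Theta(Z)$ is wandering relative
to $I$. Then, for every Borel probability measure $\mu$ on $Z$, there is a
countable invariant set $A\subset Z$ such that $(Z,\mu)$ is amenable relative
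to $I\sqcup A$.
\end{cor}
\begin{proof}
Replacing $\mu$ by a convex combination of all its translates with positive
coefficients, we may assume that it is quasi-invariant. The set $A$ of its
atoms is countable and invariant, and on $A$ we use the equivariant map
$z\mapsto\delta_z$. If $\mu(A)<1$, let $\mu'$ be the normalized non-atomic part
of $\mu$. It is quasi-invariant, and $(\mu')^3$ is concentrated on $\Theta(Z)$.
By Lemma~\ref{lem:wander} and Theorem~\ref{thm:power}, $(Z,\mu')$ is amenable
relative to $I$. This provides the maps on $Z\setminus A$.
\end{proof}

To return to topological amenability, we use \cite[Proposition~11]{ozawa} in a
form where the $\G$-set may depend on the measure. The argument is Ozawa's,
building on \cite{ar}; we repeat it because of this change.

\begin{prop}\label{prop:top}
Let a countable group $\G$ act on a topological space $Z$ and on a compact
space $Y$. Suppose that, for every Borel probability measure $\mu$ on $Z$, the
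space $(Z,\mu)$ is amenable relative to some countable $\G$-set whose
stabilizers act amenably on $Y$. Then $(Z\times Y,\lambda)$ is amenable for
every Borel probability measure $\lambda$. If $Z$ is compact, then the action
on $Z\times Y$ is amenable.
\end{prop}
\begin{proof}
Let $E\subset\G$ be finite and $\e>0$. Let $\mu$ be the projection of $\lambda$
to $Z$, and let $I$ be the corresponding $\G$-set. Choose a Borel map
$\zeta\colon Z\to\prob(I)$ with $\int\|s\zeta_z-\zeta_{sz}\|\,d\mu<\e$ for
$s\in E$. Then choose a finite $F\subset I$ with
$\int\zeta_z(I\setminus F)\,d\mu<\e$.

Write each $i\in I$ as $\sigma(i)v(i)$, where $\sigma(i)\in\G$ and $v(i)$ is a
fixed representative of the orbit of $i$. The element
$\sigma(si)^{-1}s\sigma(i)$ belongs to $\G^{v(i)}$. For each representative
$v$, choose a continuous map $\nu^v\colon Y\to\prob(\G^v)$ that is equivariant
up to $\e$ under the finitely many such elements with $s\in E$ and
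$i\in F\cap\G v$. The maps
$\kappa^i_y=\sigma(i)\nu^{v(i)}_{\sigma(i)^{-1}y}$ satisfy
$\|s\kappa^i_y-\kappa^{si}_{sy}\|<\e$ for $s\in E$ and $i\in F$. Therefore
$\eta_{z,y}=\sum_i\zeta_z(i)\kappa^i_y\in\prob(\G)$ satisfies
\[
\|s\eta_{z,y}-\eta_{sz,sy}\|
\le\e+2\zeta_z(I\setminus F)+\|s\zeta_z-\zeta_{sz}\|
\]
for $s\in E$. The integral of the right hand side is less than $4\e$, which
proves the first assertion.

Now suppose that $\Omega=Z\times Y$ is compact. For a continuous
$\eta\colon\Omega\to\prob(\G)$, let
$f_\eta(x)=\sum_{s\in E}\|s\eta_x-\eta_{sx}\|$. For a regular probability
measure $\lambda$, Borel maps into $\prob(\G)$ can be approximated by
continuous ones in $L^1(\lambda+\sum_{s\in E}s\lambda)$. So the first assertion
gives $\inf_\eta\int f_\eta\,d\lambda=0$. The set of real $f\in C(\Omega)$ that
dominate some $f_\eta$ is convex. If it were disjoint from the open convex set
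$\{f : \max f<\e\}$, the Hahn-Banach theorem would give a regular probability
measure $\lambda$ with $\int f_\eta\,d\lambda\geq\e$ for all $\eta$. Hence
$\max f_\eta<\e$ for some $\eta$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:fine}]
If $\G$ acts amenably on $\dk\times Y$, then $\G^z$ acts amenably on
$\{z\}\times Y$. For the converse, it suffices to treat each finitely generated
subgroup of $\G$. The hypothesis passes to subgroups, so we may assume that
$\G$ is countable. Let $\mu$ be a Borel probability measure on $\dk$. On the
countable set $V(K)$, we use the equivariant map $x\mapsto\delta_x$. On $\bk$,
we apply Corollary~\ref{cor:atoms}, whose hypotheses hold by
Lemmas~\ref{lem:cycle} and~\ref{lem:fine}. It follows that $(\dk,\mu)$ is
amenable relative to $V(K)\sqcup A$ for some countable invariant set
$A\subset\bk$. All stabilizers of this $\G$-set act amenably on $Y$, and
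Proposition~\ref{prop:top} completes the proof.
\end{proof}

Suppose that $K$ is uniformly fine and $z\in\bk$. Then \cite[Lemma~8]{ozawa}
provides almost $\G^z$-invariant elements of $\prob(V(K))$. By
Proposition~\ref{prop:top} with $Z$ a point, applied to countable subgroups of
$\G^z$, the group $\G^z$ acts amenably on $Y$ as soon as the vertex stabilizers
do. This explains why boundary points do not appear in Ozawa's hypothesis.

\section{Applications}\label{sec:app}
An isometric action of $\G$ on $X$ is \emph{acylindrical} if for every $D$
there are $R$ and $N$ such that, whenever $d(a,b)\geq R$, at most $N$ elements
$g\in\G$ satisfy $d(a,ga)\le D$ and $d(b,gb)\le D$.

\begin{proof}[Proof of Theorem~\ref{thm:acyl}]
Part (1) follows from Lemma~\ref{lem:cycle} and Theorem~\ref{thm:power}.
If the action is acylindrical, Lemma~\ref{lem:triple} shows that the action on
$\Theta(\bx)$ is wandering relative to $\G$. Moreover, the stabilizer of every
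point of $\bx$ is amenable \cite[Lemma~5.4]{oyakawa2}. So $(\bx,\mu)$ is
amenable, by Corollary~\ref{cor:atoms} and Proposition~\ref{prop:top} with $Y$
a point. Its orbit equivalence relation is then amenable, and hence hyperfinite
on a conull set by the Connes-Feldman-Weiss theorem \cite{cfw}.
\end{proof}

A continuous action of a countable group on a Polish space that is amenable for
every measure is topologically amenable, in the sense of uniform convergence on
compact sets (\cite[Theorem~A.3.1]{fksv}; see \cite[Section~5]{oyakawa2}).
Thus the topological amenability obtained in \cite{oyakawa2} for one Cayley
graph holds for every acylindrical action as in Theorem~\ref{thm:acyl}.

Next, let $(M,\rho)$ be a compact metric space with at least three points.
A countable group $\G$ acts on $M$ as a \emph{convergence group} if it acts
properly discontinuously on $\Theta(M)$. Equivalently, every sequence of
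distinct elements of $\G$ has a subsequence that converges to a constant map,
locally uniformly on the complement of one point. An element is
\emph{loxodromic} if it has infinite order and exactly two fixed points.
A subgroup is \emph{parabolic} if it is infinite, fixes a point, and contains
no loxodromic element. The stabilizer of a point of $M$ is finite, virtually
cyclic, or parabolic. See \cite{tukia}\cite{bowditch2} for these facts.

Write $B(z,\kappa)$ for the open ball. The description by sequences shows that,
for every $\kappa>0$ and all $g$ outside a finite set $F_\kappa\subset\G$,
there are points $g^\pm\in M$ such that
\begin{equation}\label{eq:ns}
g\big(M\setminus B(g^-,\kappa)\big)\subset B(g^+,\kappa).
\end{equation}

\begin{lem}\label{lem:conv}
A convergence action has no expanding cycles.
\end{lem}
\begin{proof}
Given $\e>0$, take $\kappa\le\e/6$ so small that $M$ is not covered by two balls
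of radius $\kappa$. Put $Z_g=M$ for $g\in F_\kappa$, and
\[
Z_g=\{z\in M : \rho(gz,g^+)\le3\kappa\}
\]
otherwise. Condition (a) is clear for $g\notin F_\kappa$. For $g\in F_\kappa$,
it holds with a small $r$ by uniform continuity.

Suppose that (b) fails for $z$ and $T$. As $T$ is finite, there is a cycle
$t_0,t_1,\ldots,t_m=t_0$ in $T$, with $m\geq1$, such that $z_j=t_jz$ and
$g_j=t_jt_{j-1}^{-1}$ satisfy $z_{j-1}\notin Z_{g_j}$ for all $j$ modulo $m$.
Thus $g_j\notin F_\kappa$ and $\rho(z_j,g_j^+)>3\kappa$. By \eqref{eq:ns} for
$g_{j+1}$, we also have $\rho(z_j,g_{j+1}^-)<\kappa$. Hence $B(g_j^+,\kappa)$
is disjoint from $B(g_{j+1}^-,\kappa)$, and $g_{j+1}$ maps it into
$B(g_{j+1}^+,\kappa)$. It follows that $g_m\cdots g_1=1$ maps
$M\setminus B(g_1^-,\kappa)$ into $B(g_m^+,\kappa)$. This contradicts the
choice of $\kappa$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:conv}]
The condition is necessary because a parabolic subgroup fixes a point of $M$.
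If it holds, then all point stabilizers act amenably on $Y$, since those that
are not parabolic are amenable. The action on $\Theta(M)$ is wandering relative
to $\G$. So Lemma~\ref{lem:conv}, Corollary~\ref{cor:atoms} and
Proposition~\ref{prop:top} show that the action on $M\times Y$ is amenable.
For the last assertions, take $Y$ to be a point or $\beta\G$.
\end{proof}

A left-equivariant compactification $\bar\G$ of $\G$ is \emph{small at
infinity} if $g\mapsto f(gt)-f(g)$ belongs to $c_0(\G)$ for all $f\in C(\bar\G)$
and $t\in\G$. The following was proved for relatively hyperbolic groups in
\cite[Proposition~12]{ozawa}.

\begin{prop}\label{prop:small}
A convergence group whose parabolic subgroups are amenable acts amenably on a
compactification that is small at infinity.
\end{prop}
\begin{proof}
Let $\UU\in\beta\G\setminus\G$ be a free ultrafilter. Letting $\kappa\to0$ in
\eqref{eq:ns}, we see that the map $z\mapsto\lim_{g\to\UU}gz$ is constant off at
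most one point on each finite subset of $M$, and therefore on $M$. Call this
constant $a(\UU)$. Then $a(s\,\UU\,t)=sa(\UU)$ for $s,t\in\G$. If $z_1,z_2,z_3$
are fixed distinct points, then $a(\UU)$ is the value taken by at least two of
the three continuous functions $\UU\mapsto\lim_{g\to\UU}gz_i$. Hence $a$ is
continuous.

Let $\bar\G$ be the spectrum of the algebra of functions in $C(\beta\G)$ whose
restriction to $\beta\G\setminus\G$ has the form $f\circ a$ with $f\in C(M)$.
This compactification is small at infinity, and $\bar\G\setminus\G$ is a closed
invariant subset of $M$. The action on this subset is amenable by
Theorem~\ref{thm:conv}, and on $\G$ we have the equivariant map
$g\mapsto\delta_g$. Proposition~\ref{prop:top}, with $Y$ a point, shows that the
action on $\bar\G$ is amenable.
\end{proof}

A group with such a compactification is bi-exact; see Section~5.3 and
Chapter~15 of \cite{bo}. By \cite{solid}, the von Neumann algebra of every group
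in Proposition~\ref{prop:small} is therefore solid.

\end{document}
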